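\documentclass[10pt,a4paper]{article}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\usepackage[T1]{fontenc}
\usepackage{lmodern}

\setlist[enumerate]{label=(\roman*),leftmargin=2.3em,itemsep=2pt,topsep=4pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\gldim}{gl.dim}

\title{A noetherian domain that is primitive on one side only}
\author{Claude}
\date{Autonomous unpublished manuscript}

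\begin{document}
\maketitle

\begin{abstract}
Amitsur and Small determined when a polynomial ring over a division ring is primitive, and their criterion does not distinguish left from right. For arbitrary rings, Bergman showed in 1964 that primitivity is not left--right symmetric. Whether it is symmetric for rings that are noetherian on both sides is a long-standing question. We answer it in the negative. Over every field we construct a left and right noetherian domain $R$, of global dimension three, which is left primitive but not right primitive. The asymmetry persists when central variables are adjoined: every polynomial ring $R[u_1,\ldots,u_N]$ is left primitive, and none is right primitive.
\end{abstract}

\section{Introduction}

A ring is \emph{left primitive} if it has a faithful simple left module or, equivalently, a maximal left ideal containing no nonzero two-sided ideal. Right primitive rings are defined similarly. In \cite{AmitsurSmall}, Amitsur and Small proved that a polynomial ring in $N$ central variables over a division ring $\Delta$ is primitive precisely when some matrix ring over $\Delta$ contains a subfield of transcendence degree at least $N$ over the center of $\Delta$. Their argument rests on contracting maximal left ideals to smaller polynomial rings. That step gave rise to the contraction problem which Paran answered in \cite{ParanProblem} and analyzed completely, for centrally finite division rings, in \cite{ParanCharacterization}. Here we return to primitivity, the subject from which this problem arose. The criterion of Amitsur and Small is the same for left and for right modules, and one may ask whether such symmetry is a general feature of noetherian rings.

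Without chain conditions it is not. Bergman \cite{Bergman}, answering a question of Jacobson, constructed a ring which is primitive on exactly one side. Jategaonkar \cite{Jategaonkar} later found such examples among one-sided principal ideal domains. These rings are not noetherian on both sides. The two-sided case is a well-known problem in the theory of noetherian rings (see \cite{GoodearlWarfield}), and to our knowledge it has remained open. Symmetry does hold for PI rings and for fully bounded noetherian rings, whose primitive factors are simple artinian. Other properties are known to be asymmetric for noetherian rings: Rogalski \cite{Rogalski} showed this for the strong noetherian property, and Shaul \cite{Shaul} recently did so for finiteness of the self-injective dimension.

We show that primitivity is asymmetric, even for noetherian domains of finite global dimension and for all polynomial rings over them.

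\begin{theorem}\label{thm:main}
For every field $k$ there is a $k$-algebra $R$ with the following properties:
\begin{enumerate}
\item $R$ is a left and right noetherian domain of global dimension three;
\item $R$ is left primitive, but not right primitive;
\item more generally, for every $N\ge 0$, the ring $R[u_1,\ldots,u_N]$ of polynomials in $N$ central variables is left primitive, but not right primitive.
\end{enumerate}
\end{theorem}

The construction starts from a generalized Weyl algebra $B$, generated over a commutative ring $C$ by elements $x,y$ with $yx=a\in C$ and $xc=\sigma(c)x$. A simple module containing a nonzero vector killed by $x$ is governed by the times at which a $\sigma$-orbit returns to the hypersurface $a=0$. Left modules see the returns in one direction of time, and right modules see those in the other. We arrange that the relevant orbits always return in one direction, while some orbit never returns in the other. This gives a faithful simple left module of this kind, and no faithful simple right module of this kind.

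The main task is to dispose of all other faithful simple right modules without losing the noetherian property. We do this in two steps. First, we replace $B$ by a ring $R$ of rational expressions having no pole at $x=\infty$. In Proposition~\ref{prop:obstruction} we show that a faithful simple right $R$-module must then be torsion-free over $C$. Second, we place infinitely many central variables $s_1,s_2,\ldots$ in $C$. A torsion-free module can be reduced modulo a variable on which it does not depend, and this prevents it from being simple.

Several ingredients are classical. Generalized Weyl algebras are due to Bavula \cite{Bavula}. The description of their weight modules by return times, or breaks, appears in \cite{Bavula,DGO}, and the primitivity of closely related rings was studied by Jordan \cite{Jordan}. Lemma~\ref{lem:ore} is modeled on the localization at monic polynomials of Resco, Small and Stafford \cite{RSS}. Obtaining noetherian rings by localizing in infinitely many variables goes back to Nagata \cite{Nagata}, and was used noncommutatively by Stafford and Warfield \cite{StaffordWarfield}. Our sparse set of return times was suggested by Lech's counterexample to the Skolem--Mahler--Lech theorem in positive characteristic \cite{Lech}.

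Our construction uses infinitely many variables in an essential way. It does not decide whether there is an example which is finitely generated as an algebra, or one of global dimension two.

Section~\ref{sec:prelim} collects background material. Section~\ref{sec:obstruction} introduces the ring $R$ for a general coefficient ring and compares its simple modules on the two sides. Section~\ref{sec:coefficients} builds the coefficient ring. Section~\ref{sec:proof} proves the theorem, and ends with explicit generators for a maximal left ideal of $R$ whose quotient is faithful.

\section{Preliminaries}\label{sec:prelim}

Rings have an identity element. Unless a side is specified, the terms \emph{noetherian} and \emph{Ore set} refer to both sides. An element $\theta$ of a ring $\Lambda$ is \emph{normal} if $\theta\Lambda=\Lambda\theta$.

\subsection{Standard ring-theoretic facts}

Parts (a)--(c) below can be found in \cite[Chapters~1, 2 and 7]{McConnellRobson}. Part (d) is the Nullstellensatz for Jacobson rings \cite[Theorem~4.19]{Eisenbud}.

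\begin{theorem}\label{thm:standard}
Let $\Lambda$ be a noetherian domain.
\begin{enumerate}[label=(\alph*)]
\item If $\tau$ is an automorphism of $\Lambda$ and $\delta$ is a $\tau$-derivation, then $\Lambda[z;\tau,\delta]$ is a noetherian domain of global dimension at most $\gldim\Lambda+1$.
\item If $\cS$ is an Ore set in $\Lambda$, then $\Lambda_{\cS}$ is noetherian, is flat over $\Lambda$, and has global dimension at most $\gldim\Lambda$. A $\Lambda$-module on which the elements of $\cS$ act bijectively has a unique compatible $\Lambda_{\cS}$-module structure.
\item The left, right and weak global dimensions of $\Lambda$ agree. If $\theta\ne0$ is a normal nonunit, then a nonzero $\Lambda/\theta\Lambda$-module of finite projective dimension $d$ has projective dimension $d+1$ over $\Lambda$.
\item If $\Lambda$ is a commutative principal ideal domain with infinitely many maximal ideals, then every maximal ideal of $\Lambda[u_1,\ldots,u_N]$ contracts to a maximal ideal of $\Lambda$.
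\end{enumerate}
\end{theorem}

\subsection{Generalized Weyl algebras}

Let $C$ be a commutative noetherian domain with fraction field $K$, let $\sigma$ be an automorphism of $C$, and let $0\ne a\in C$. The skew Laurent polynomial ring $K[x^{\pm1};\sigma]$, in which $xc=\sigma(c)x$, is a principal left and right ideal domain. The \emph{generalized Weyl algebra} $B=C(\sigma,a)$ is its subring generated by $C$, $x$ and $y=ax^{-1}$. Thus
\begin{equation}\label{eq:relations}
xc=\sigma(c)x,\qquad yc=\sigma^{-1}(c)y,\qquad yx=a,\qquad xy=\sigma(a)
\end{equation}
for $c\in C$, and
\[
B=\cdots\oplus Cy^2\oplus Cy\oplus C\oplus Cx\oplus Cx^2\oplus\cdots
\]
is $\Z$-graded, with $x$ in degree $1$ and $y$ in degree $-1$. The ring $B$ is a noetherian domain \cite{Bavula}. The set $C\setminus\{0\}$ is an Ore set in $B$, with localization $K[x^{\pm1};\sigma]$. By \eqref{eq:relations}, the opposite ring of $B$ is $C(\sigma^{-1},\sigma(a))$, with the same generators $x,y$. We write
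\[
A=C[x;\sigma]\subseteq B.
\]

The \emph{degree} of a nonzero Laurent polynomial is the largest exponent of $x$ occurring in it, and $\deg0=-\infty$. Setting $\deg(bf^{-1})=\deg b-\deg f$ extends the degree to the quotient division ring of $B$, where
\[
\deg(rr')=\deg r+\deg r',\qquad \deg(r+r')\le\max\{\deg r,\deg r'\}.
\]

An ideal $\fa$ of $C$ is \emph{stable} if $\sigma(\fa)=\fa$. A prime ideal $\fp$ is \emph{periodic} if $\sigma^n(\fp)=\fp$ for some $n\ge1$. Since $C$ is noetherian, the inclusion $\sigma^n(\fp)\subseteq\fp$ already forces equality. A nonzero periodic prime contains a nonzero stable ideal, namely the intersection of its finitely many translates.

\section{A one-sided obstruction to primitivity}\label{sec:obstruction}

We keep the notation $C,\sigma,a,A,B$ of the preceding section.

\begin{definition}
A polynomial in $A$ is \emph{admissible} if its leading coefficient and its constant coefficient are both units of $C$.
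\end{definition}

Products of admissible polynomials are admissible.

\begin{lemma}\label{lem:ore}
Let $f$ be admissible and let $b_1,\ldots,b_r\in B$. Then there are admissible polynomials $f',f''$ such that $f'b_i\in Bf$ and $b_if''\in fB$ for all $i$.
\end{lemma}

\begin{proof}
By passing to the opposite ring, it suffices to find $f'$. After multiplying $f$ on the left by a unit, we may write $f=1-gx$ with $g\in A$. Since $yAx\subseteq A$, for $n\ge1$ we have
\[
y^n=y^nf+y^ngx\in Bf+y^{n-1}A.
\]
Induction on $n$ gives $B=A+Bf$. Hence $B/Bf$ is a quotient of the left $A$-module $A/Af$. The latter is finitely generated over $C$, because the leading coefficient of $f$ is a unit. Moreover, $x$ acts surjectively on it, because $A=Ax+Af$ and $Ax=xA$.

Put $P=(B/Bf)^r$. Then $P$ is a noetherian $C$-module on which $x$ acts surjectively. The kernels of the powers of $x$ form an ascending chain of $C$-submodules, so $x$ acts bijectively. Let $m\in P$ be the class of $(b_1,\ldots,b_r)$. The chains
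\[
\sum_{i=0}^nCx^im\qquad\text{and}\qquad\sum_{i=0}^nCx^{-i}m\qquad(n\ge0)
\]
both stabilize. The first yields a monic $f_1\in A$ with $f_1m=0$. The second yields $m\in\sum_{i=1}^nCx^im$ for some $n$, and thus a polynomial $f_2\in A$ with constant coefficient $1$ and $f_2m=0$. For $l>\deg f_2$, the polynomial $f'=x^lf_1+f_2$ is admissible and annihilates $m$.
\end{proof}

The admissible polynomials therefore form an Ore set, but we shall need the freedom to invert only some of them. For the rest of this section, fix an Ore set $\cS$ of $B$ which consists of admissible polynomials and contains $1+x$. Put
\begin{equation}\label{eq:R}
T=B_{\cS},\qquad R=\{r\in T:\deg r\le0\},\qquad\theta=(1+x)^{-1}.
\end{equation}
Note that $C\subseteq R$.

\begin{lemma}\label{lem:noetherian}
The ring $R$ is a noetherian domain. The element $\theta$ is normal in $R$, and
\[
R[\theta^{-1}]=T,\qquad R/\theta R\cong C.
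\]
\end{lemma}

\begin{proof}
Let $T_n=\{r\in T:\deg r\le n\}$. Since $\theta$ is a unit of $T$ of degree $-1$, we have $T_n=\theta^{-n}R=R\theta^{-n}$. Thus $\theta$ is normal in $R$, and $T=R[\theta^{-1}]$. Let $r=f^{-1}b\in R$, with $f\in\cS$ and $b\in B$. As $\deg b\le\deg f$ and the leading coefficient of $f$ is a unit, there is $c\in C$ with $\deg(b-fc)<\deg f$. Then $r-c\in T_{-1}=\theta R$. Since $C\cap T_{-1}=0$, it follows that $R/\theta R\cong C$.

Let $z$ be a central variable, and consider the ring
\[
\widetilde B=\bigoplus_{n\in\Z}(B\cap T_n)z^n\subseteq B[z^{\pm1}].
\]
The automorphism of $B[z^{\pm1}]$ which fixes $z$ and sends a homogeneous element $b\in B$ to $bz^{\deg b}$ maps $B[z]$ onto $\widetilde B$. Hence $\widetilde B$ is noetherian. To a right ideal $I$ of $R$ we attach the right ideal
\[
\widetilde I=\bigoplus_{n\in\Z}(B\cap IT_n)z^n
\]
of $\widetilde B$. If $b\in B$ and $f\in\cS$ has degree $n$, then $T_n=Rf$, so $IT_n=If$ and
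\[
bf^{-1}\in I\Longleftrightarrow bz^n\in\widetilde I.
\]
Thus $I\mapsto\widetilde I$ is injective and preserves inclusions, and $R$ is right noetherian. The same argument applies on the left.
\end{proof}

\begin{lemma}\label{lem:nilpotent}
Let $M$ be a left or right $B$-module on which $x$ acts locally nilpotently. Then $M$ is a $T$-module, and its submodules over $B$, over $T$ and over $R$ are the same.
\end{lemma}

\begin{proof}
We treat left modules, the other case being symmetric. Up to a unit of $C$, an element of $\cS$ has the form $1-gx$ with $g\in A$. Since $(gx)^n\in Ax^n$, the element $gx$ acts locally nilpotently. Hence $1-gx$ acts bijectively on every $B$-submodule of $M$, and every $B$-submodule is a $T$-submodule.

The element $1-\theta=\theta x=x\theta$ also acts locally nilpotently. Therefore $\theta^{-1}m=\sum_{n\ge0}(1-\theta)^nm\in Rm$ for all $m\in M$. Since $T=R[\theta^{-1}]$, every $R$-submodule is a $T$-submodule.
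\end{proof}

We first give a sufficient condition for left primitivity.

\begin{proposition}\label{prop:left}
Suppose that $C$ has a maximal ideal $\fm$ such that
\[
a\in\fm,\qquad\sigma^n(a)\notin\fm\ \text{ for all }n\ge1,\qquad\bigcap_{n\ge0}\sigma^{-n}(\fm)=0.
\]
Then $W=B/(Bx+B\fm)$ is a faithful simple left $R$-module.
\end{proposition}

\begin{proof}
Let $w$ be the class of $1$. Since $yx=a\in\fm$, we have
\[
W=\bigoplus_{n\ge0}Cy^nw,\qquad Cy^nw\cong C/\sigma^{-n}(\fm).
\]
The first two hypotheses show that $\fm$ is not periodic. The summands are therefore pairwise nonisomorphic simple $C$-modules, and each $B$-submodule of $W$ is a sum of some of them. For $n\ge1$,
\[
xy^nw=y^{n-1}\sigma^n(a)w\ne0.
\]
Hence every nonzero $B$-submodule contains $w$, and $W$ is simple over $B$. As $x$ acts locally nilpotently, $W$ is a simple $R$-module by Lemma~\ref{lem:nilpotent}.

Suppose that a nonzero element $f^{-1}b$ of $R$ annihilates $W$, where $f\in\cS$ and $b\in B$. Then $b$ annihilates $W$. Since $W$ is a graded $B$-module, each homogeneous component of $b$ annihilates it as well. Multiplying a nonzero component by a suitable power of $x$ or $y$ gives a nonzero element of $C$ which annihilates $W$. This element lies in every $\sigma^{-n}(\fm)$ with $n\ge0$, contrary to the third hypothesis.
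\end{proof}

On the right, it is the negative powers of $\sigma$ that matter.

\begin{proposition}[One-sided obstruction]\label{prop:obstruction}
Suppose that every maximal ideal of $C$ containing $a$ contains either a nonzero element fixed by $\sigma$, or $\sigma^{-d}(a)$ for some $d\ge1$. Then every faithful simple right $R$-module is a $T$-module and is torsion-free over $C$.
\end{proposition}

\begin{proof}
Let $M$ be a faithful simple right $R$-module. Since $\theta$ is normal, its kernel and image on $M$ are submodules. As $M\theta\ne0$, the element $\theta$ acts bijectively. Thus $M$ is a $T$-module.

\emph{Step 1. For each $m\in M$, the $C$-module $mA$ is finitely generated.}
We may assume that $m\ne0$. Then $M=m\theta R$, so $m=m\theta r$ for some $r\in R$. Write $\theta r=bf^{-1}$ with $b\in B$ and $f\in\cS$. Then $\deg b<\deg f$ and $m(f-b)=0$. For large $l$, the element $(f-b)x^l$ lies in $A$, annihilates $m$, and has a unit as its leading coefficient. The claim follows by division with remainder.

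\emph{Step 2. No nonzero element of $M$ is annihilated by a nonzero stable ideal of $C$.}
Let $\fa$ be a nonzero stable ideal. Then $B\fa=\fa B$, so the right ideal $\fa T$ is closed under left multiplication by $B$. For $f\in\cS$, the right ideals $f^{-n}\fa T$ form an ascending chain. This chain stabilizes, whence $f^{-1}\fa T=\fa T$. So $\fa T$ is a two-sided ideal of $T$. If $m\ne0$ and $m\fa=0$, then
\[
M\fa=mT\fa\subseteq m\fa T=0,
\]
which contradicts faithfulness. In particular, no nonzero element of $M$ is annihilated by a nonzero periodic prime.

From now on, assume for a contradiction that $M$ has nonzero $C$-torsion.

\emph{Step 3. The element $x$ does not act injectively on $M$.}
Since $C$ is noetherian, there is $m\in M$ whose annihilator in $C$ is a nonzero prime $\fp$. By Step~2, $\fp$ is not periodic. We have $mx^nc=m\sigma^n(c)x^n$ for $c\in C$. If $x$ acted injectively, the annihilator of $mx^n$ would be $\sigma^{-n}(\fp)$ for every $n\ge0$. The $C$-module $mA$ would then have infinitely many associated primes, contrary to Step~1.

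\emph{Step 4. The module $M$ is not faithful.}
The kernel of $x$ on $M$ is a nonzero $C$-submodule. Choose an element $m$ in it whose annihilator in $C$ is a prime $\fp$. Since $\sigma(a)=xy\in\fp$, this prime is nonzero, and by Step~2 it is not periodic. We have
\[
mB=\sum_{n\ge0}M_n,\qquad\text{where }M_n=mCy^n.
\]
As $y^nx^n\in C$, the element $x^{n+1}$ annihilates $M_n$. By Lemma~\ref{lem:nilpotent}, the module $mB$ and all its $B$-submodules are $R$-submodules of $M$. Hence $M=mB$, and $M$ is simple over $B$.

The $C$-module $M_n$ is annihilated by $\sigma^n(\fp)$. A finite product of ideals $\sigma^n(\fp)$ with $n\ge1$ is not contained in $\fp$, whereas each nonzero element of $M_0\cong C/\fp$ has annihilator $\fp$. Therefore
\begin{equation}\label{eq:direct}
M_0\cap\sum_{n\ge1}M_n=0.
\end{equation}
If $c\in C\setminus\fp$, then $m\in mcB=\sum_{n\ge0}mcCy^n$, and \eqref{eq:direct} gives $m\in mcC$. Thus $\fp$ is a maximal ideal.

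The maximal ideal $\sigma^{-1}(\fp)$ contains $a$. It contains no nonzero element fixed by $\sigma$, since such an element would generate a stable ideal annihilating $m$. By hypothesis, then, $\sigma^{1-d}(a)\in\fp$ for some $d\ge1$. It follows that
\[
my^dx=my^{d-1}a=m\sigma^{1-d}(a)y^{d-1}=0,
\]
so $my^dB=\sum_{n\ge d}M_n$. By \eqref{eq:direct}, this submodule does not contain $m$, and hence it is zero. Consequently $M=M_0+\cdots+M_{d-1}$ is annihilated by the nonzero ideal $\fp\,\sigma(\fp)\cdots\sigma^{d-1}(\fp)$ of $C$. This is the required contradiction.
\end{proof}

\section{The coefficient ring}\label{sec:coefficients}

Fix a field $k$. We now construct coefficient rings satisfying the hypotheses of both Proposition~\ref{prop:left} and Proposition~\ref{prop:obstruction}. The return times will be prescribed by the function $\gamma:\Z\to\Z_{\ge0}$ given by
\[
\gamma(n)=
\begin{cases}
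-n,&n<0,\\
n-\lfloor\sqrt n\rfloor^2,&n\ge0.
\end{cases}
\]

\begin{lemma}\label{lem:gamma}
The function $\gamma$ has the following properties.
\begin{enumerate}[label=(\alph*)]
\item For each $n\in\Z$ there is $d\ge1$ with $\gamma(n+d)=\gamma(n)$.
\item For each $d\ge1$, only finitely many $n\in\Z$ satisfy $\gamma(n+d)=\gamma(n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) holds because $\gamma(r^2+c)=c$ whenever $r\ge c\ge0$. For (b), suppose that $\gamma(n+d)=\gamma(n)$. As $\gamma$ is injective on the negative integers, $n\ge-d$. If $n\ge0$, write $n=r^2+c$ with $0\le c\le2r$. Then $n+d=r'^2+c$ for some $r'>r$, so $d\ge2r+1$. This bounds $r$, and hence $n$.
\end{proof}

Let $t_i,a_i$, for $i\in\Z$, be independent variables. Put
\[
F=k(t_i,\ a_i:i\in\Z),\qquad E=k(t_i,\ a_i-a_0:i\in\Z),\qquad a=a_0.
\]
Then $F=E(a)$, and $a$ is transcendental over $E$. Let $\sigma$ be the $k$-automorphism of $F$ with $\sigma(t_i)=t_{i+1}$ and $\sigma(a_i)=a_{i+1}$. It satisfies $\sigma(E)=E$.

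Take further independent variables $\xi_i$ for $i\in\Z$ and $\zeta_c$ for $c\ge1$, and set $\zeta_0=0$. The assignment
\[
t_i\longmapsto t_i,\qquad a_i\longmapsto\zeta_{\gamma(-i)}+t_0\xi_i
\]
sends the generators of $F$ to algebraically independent elements. It therefore embeds $F$ in the rational function field $k(t_i,\xi_i,\zeta_c)$. Let $\nu$ be the restriction to $E$ of the $t_0$-adic valuation of this field, and define
\[
\nu_n=\nu\circ\sigma^{-n},\qquad D_0=\{h\in E:\nu_n(h)\ge0\text{ for all }n\in\Z\}.
\]
The ring $D_0$ contains $k[t_i,\ a_i-a_0:i\in\Z]$, and $\sigma(D_0)=D_0$. For $h\in D_0$, let $\rho_n(h)$ be the value at $t_0=0$ of the image of $\sigma^{-n}(h)$. Then $\rho_n$ is a $k$-algebra homomorphism from $D_0$ to a field, and it vanishes exactly on the elements with $\nu_n(h)>0$. On generators it is given by
\begin{equation}\label{eq:residues}
\rho_n(t_n)=0,\qquad
\rho_n(t_i)=t_{i-n}\ \ (i\ne n),\qquad
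\rho_n(a_i-a_0)=\zeta_{\gamma(n-i)}-\zeta_{\gamma(n)}.
\end{equation}

We shall twice use the following observation. A unique factorization domain in which any two nonassociate prime elements are comaximal is a principal ideal domain. Indeed, the greatest common divisor of any two elements then generates the same ideal as they do, and principal ideals satisfy the ascending chain condition.

\begin{lemma}\label{lem:pid}
The ring $D_0$ is a principal ideal domain. Up to units, its prime elements are the pairwise nonassociate elements $t_n$, $n\in\Z$, and $\ker\rho_n=t_nD_0$.
\end{lemma}

\begin{proof}
Let $g$ be a nonzero polynomial over $k$ in the elements $t_i$ and $a_i-a_0$ with $|i|\le r$. By Lemma~\ref{lem:gamma}(b), for all but finitely many $n$ we have $|n|>r$ and the numbers $\gamma(n-i)$, $|i|\le r$, are pairwise distinct. For such $n$, the elements
\[
t_{i-n}\quad(|i|\le r),\qquad\zeta_{\gamma(n-i)}-\zeta_{\gamma(n)}\quad(0<|i|\le r)
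\]
are algebraically independent over $k$. Hence $\rho_n(g)\ne0$ by \eqref{eq:residues}. It follows that every nonzero $h\in E$ satisfies $\nu_n(h)=0$ for all but finitely many $n$.

We have $\nu_n(t_n)=1$, and $\nu_n(t_i)=0$ for $i\ne n$. So each nonzero $h\in D_0$ is the product of $\prod_nt_n^{\nu_n(h)}$ and a unit. Thus $D_0$ is a unique factorization domain with the stated primes, and $\ker\rho_n=t_nD_0$. Finally, if $i\ne j$, then $\rho_n(t_i+t_j)\ne0$ for all $n$. So $t_i+t_j$ is a unit, and the observation above applies.
\end{proof}

Next we adjoin variables $s_1,s_2,\ldots$ fixed by $\sigma$. Let $\cU$ be the set of elements of the unique factorization domain $D_0[s_1,s_2,\ldots]$ which are divisible by no $t_n$ and by no $s_j$. It is multiplicatively closed and $\sigma(\cU)=\cU$. Define
\[
D=D_0[s_1,s_2,\ldots]_{\cU}.
\]
This is a unique factorization domain whose primes, up to units, are the $t_n$ and the $s_j$. The sum of any two distinct elements in this list lies in $\cU$, so $D$ is a principal ideal domain. The map $\rho_n$ extends to $D$ by $s_j\mapsto s_j$, and the extension has kernel $t_nD$.

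For $N\ge0$, put
\[
C_N=D[a,u_1,\ldots,u_N],
\]
where the $u_l$ are variables fixed by $\sigma$. Since $\sigma(a)-a=a_1-a_0\in D$, the map $\sigma$ is an automorphism of the noetherian domain $C_N$.

\begin{lemma}\label{lem:hypotheses}
For every $N\ge0$, the triple $(C_N,\sigma,a)$ satisfies the hypotheses of Proposition~\ref{prop:left} and of Proposition~\ref{prop:obstruction}.
\end{lemma}

\begin{proof}
For Proposition~\ref{prop:left}, take
\[
\fm=(t_0,\ a,\ u_1-t_{-1},\ \ldots,\ u_N-t_{-N}).
\]
Then $C_N/\fm\cong D/t_0D$, so $\fm$ is maximal. It is the kernel of the extension of $\rho_0$ to $C_N$ given by $a\mapsto0$ and $u_l\mapsto t_{-l}$. Since $\gamma(-i)=i$ for $i\ge0$, this extension satisfies
\begin{equation}\label{eq:generic}
t_i\longmapsto t_i,\qquad a_i\longmapsto\zeta_i,\qquad s_j\longmapsto s_j,\qquad u_l\longmapsto t_{-l}
\end{equation}
for $i,j\ge1$ and $1\le l\le N$. In particular, $\sigma^n(a)=a_n\notin\fm$ for $n\ge1$.

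Suppose that $\bigcap_{n\ge0}\sigma^{-n}(\fm)\ne0$. After clearing denominators, we find in this ideal a nonzero polynomial $g$ over $k$ in the variables $t_i,a_i,s_j,u_l$. For large $n$, the polynomial $\sigma^n(g)$ involves only the variables listed in \eqref{eq:generic}. Their images are algebraically independent over $k$, so $\sigma^n(g)\notin\fm$. This is a contradiction.

For Proposition~\ref{prop:obstruction}, let $\fn$ be a maximal ideal of $C_N$ containing $a$. By Theorem~\ref{thm:standard}(d), it contains some $s_j$ or some $t_n$. The elements $s_j$ are fixed by $\sigma$, so we may assume that $t_n\in\fn$. By Lemma~\ref{lem:gamma}(a), there is $d\ge1$ with $\gamma(n+d)=\gamma(n)$. Then $\rho_n(a_{-d}-a_0)=0$ by \eqref{eq:residues}. Hence $a_{-d}-a_0\in t_nD$, and $\sigma^{-d}(a)=a_{-d}\in\fn$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

Write $B_N=C_N(\sigma,a)$ and $B=B_0$, so that $B_N=B[u_1,\ldots,u_N]$. Let
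\[
B'=D_0[a](\sigma,a)\subseteq B
\]
be the generalized Weyl algebra formed without the variables $s_j$. Let $\cA$ be the set of admissible polynomials over $D_0[a]$, and let $\cS$ be the multiplicative subset of $B$ generated by $\cA$ and $D^\times$. It is important that the elements of $\cA$ do not involve the $s_j$.

\begin{lemma}\label{lem:S}
For every $N\ge0$, the set $\cS$ is an Ore set of $B_N$ which consists of admissible polynomials and contains $1+x$.
\end{lemma}

\begin{proof}
Only the Ore condition requires proof. It suffices to check it on generators of $\cS$, and it is trivial for the units in $D^\times$. Let $f\in\cA$ and $b\in B_N$. There is $v\in\cU$ such that $vb$ is a polynomial in the central variables $s_j,u_l$, with coefficients $b_1,\ldots,b_r\in B'$. Lemma~\ref{lem:ore}, applied to $B'$, gives $f'\in\cA$ with $f'b_i\in B'f$ for all $i$. Then $f'v\in\cS$ and $(f'v)b\in B_Nf$. The proof on the other side is the same.
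\end{proof}

From now on, $T$ and $R$ denote the rings \eqref{eq:R} attached to $B$ and $\cS$. The degree in $x$ of a polynomial in $T[u_1,\ldots,u_N]$ is the largest degree of its coefficients. Hence the rings \eqref{eq:R} attached to $B_N$ and $\cS$ are
\[
T[u_1,\ldots,u_N]\qquad\text{and}\qquad R[u_1,\ldots,u_N].
\]

\begin{proposition}\label{prop:right}
For every $N\ge0$, the ring $R[u_1,\ldots,u_N]$ has no faithful simple right module.
\end{proposition}

\begin{proof}
Suppose that $M$ is such a module. By Lemma~\ref{lem:hypotheses} and Proposition~\ref{prop:obstruction}, $M$ is a module over $T[u_1,\ldots,u_N]$ and is torsion-free over $C_N$. Let $K$ be the fraction field of $C_N$, and put $\Lambda=K[x^{\pm1};\sigma]$. Since $\Lambda$ is the localization of $B_N$ at $C_N\setminus\{0\}$, the module $M$ embeds in
\[
M'=M\otimes_{B_N}\Lambda,
\]
and each nonzero element of $M'$ has a nonzero $C_N$-multiple in $M$.

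We claim that every $f\in\cA$ acts injectively on $M'$. Suppose that $m'f=0$ with $m'\ne0$, and choose $c\in C_N$ with $0\ne m'c\in M$. By the Ore condition, $cf'\in fB_N$ for some $f'\in\cS$. Then $(m'c)f'=0$. This is impossible, because $f'$ acts bijectively on $M$, and the claim follows.

Fix $0\ne m\in M$. Its annihilator in $\Lambda$ is a principal right ideal $g\Lambda$. Choose $j$ such that the coefficients of $g$ do not involve $s_j$, that is, such that they lie in
\[
K'=F(u_1,\ldots,u_N,\ s_i:i\ne j).
\]
The discrete valuation ring $O=K'[s_j]_{(s_j)}$ has fraction field $K$, contains $C_N$, and satisfies $\sigma(O)=O$. Setting $s_j=0$ gives a ring homomorphism
\[
O[x^{\pm1};\sigma]\longrightarrow K'[x^{\pm1};\sigma]\subseteq\Lambda,\qquad h\longmapsto\overline h.
\]
It fixes $g$ and every element of $\cA$, and it maps $D^\times$ into $K'^\times$. So for each $f\in\cS$, the element $\overline f$ is a product of elements of $\cA$ and nonzero elements of $K$. By the claim, $\overline f$ acts injectively on $M'$. In particular, $\overline f\ne0$.

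The element $s_j$ is central in $R[u_1,\ldots,u_N]$, and $M$ is faithful and simple. Hence $M=Ms_j$, and $m=mrs_j$ for some $r\in R[u_1,\ldots,u_N]$. Write $r=bf^{-1}$ with $b\in B_N$ and $f\in\cS$. Then $m(f-bs_j)=0$, so
\[
f-bs_j=gh
\]
for some $h\in\Lambda$. The left side lies in $O[x^{\pm1};\sigma]$ and has the nonzero reduction $\overline f$. Thus $g$ and $h$ are nonzero. Write $h=s_j^eh_1$, where $e\in\Z$ and $h_1\in O[x^{\pm1};\sigma]$ has nonzero reduction. As $K'[x^{\pm1};\sigma]$ is a domain, $gh_1$ also has nonzero reduction, which forces $e=0$. Reducing the equation gives $\overline f=g\overline h$. Therefore $m\overline f=0$ in $M'$, although $\overline f$ acts injectively. This contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:noetherian} and~\ref{lem:S}, the ring $R$ is a noetherian domain. It is a $k$-algebra because $\sigma$ fixes $k$. For each $N\ge0$, the ring $R[u_1,\ldots,u_N]$ is left primitive by Lemma~\ref{lem:hypotheses} and Proposition~\ref{prop:left}. It is not right primitive by Proposition~\ref{prop:right}. This proves (ii) and (iii).

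We are left to compute the global dimension. The element $x^iy^i=a_1\cdots a_i$ is a monic polynomial of degree $i$ in $a$ over $D$. For $n\ge0$ we have
\[
x^{i+n}y^i=\sigma^n(x^iy^i)x^n,\qquad x^iy^{i+n}=(x^iy^i)y^n.
\]
Hence the monomials $x^iy^j$, with $i,j\ge0$, form a left $D$-basis of $B$. Moreover,
\[
yc=\sigma^{-1}(c)y\quad(c\in D),\qquad yx=xy+(a_0-a_1).
\]
So $B$ is an iterated Ore extension $D[x;\sigma][y;\tau,\delta]$, where $\tau$ is the automorphism which restricts to $\sigma^{-1}$ on $D$ and fixes $x$. Since $D$ is a principal ideal domain, Theorem~\ref{thm:standard}(a),(b) gives $\gldim T\le3$. As $T=R[\theta^{-1}]$ is flat over $R$, every $T$-module has flat dimension at most three over $R$.

The ring $R/\theta R\cong D[a]$ has global dimension two. By Theorem~\ref{thm:standard}(c), we have $\gldim R\ge3$, and every $R$-module annihilated by $\theta$ has flat dimension at most three. Taking extensions and direct limits, the same bound holds for every $\theta$-torsion module. If $M$ has no $\theta$-torsion, the exact sequence
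\[
0\longrightarrow M\longrightarrow M[\theta^{-1}]\longrightarrow M[\theta^{-1}]/M\longrightarrow0
\]
shows that $M$ also has flat dimension at most three. An arbitrary module is an extension of modules of these two kinds. So the weak global dimension of $R$ is at most three, and $\gldim R=3$ by Theorem~\ref{thm:standard}(c).
\end{proof}

The asymmetry can be seen in a single pair of one-sided ideals.

\begin{example}[A maximal left ideal and its mirror image]\label{ex:mirror}
Consider the left ideal and the right ideal
\[
L=R\,\frac{x}{1+x}+R\,t_0,\qquad L'=\frac{x}{1+x}\,R+t_1R.
\]
Since $x(1+x)^{-1}=1-\theta$, the element $\theta$ fixes the canonical generator of $R/L$. Being normal, $\theta$ acts surjectively on this noetherian module, and hence bijectively. Therefore
\[
R/L\cong T/(Tx+Tt_0).
\]
Put $\fm=(t_0,a)\subseteq D[a]$. As $a=yx$, Lemma~\ref{lem:nilpotent} identifies this quotient with the module $W=B/(Bx+B\fm)$ of Proposition~\ref{prop:left}. Thus $L$ is a maximal left ideal of $R$ containing no nonzero two-sided ideal.

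In the same way, using $a_1=xy$, we obtain
\[
R/L'\cong B/(xB+\sigma(\fm)B)=\bigoplus_{n\ge0}my^nD[a],
\]
where $m$ is the class of $1$. The $n$th summand is a simple $D[a]$-module with annihilator $\sigma^{n+1}(\fm)$. These annihilators are distinct, so every submodule is a sum of summands. For $n\ge1$ we have $my^nx=m\,a_{1-n}\,y^{n-1}$, and \eqref{eq:residues} gives
\[
my^nx=0\Longleftrightarrow a_{-n}\in\fm\Longleftrightarrow\gamma(n)=0\Longleftrightarrow n\text{ is a perfect square}.
\]
The nonzero submodules of $R/L'$ are therefore exactly
\[
mB\supsetneq myB\supsetneq my^4B\supsetneq my^9B\supsetneq\cdots,
\]
and the quotient by $my^{r^2}B$ is annihilated by $t_1t_2\cdots t_{r^2}$. So the left module $R/L$ is faithful and simple, while the right module $R/L'$ has an infinite descending chain of submodules and no faithful simple subquotient.
\end{example}

\end{document}
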